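\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\vabs}{\widehat{v}}
\newcommand{\eps}{\varepsilon}

\title{Exact Envy-Freeness with a Near-Cubic Number of Queries in Cake-cutting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many questions must be asked in order to divide a cake among $n$ agents without envy. We present a randomized protocol in the Robertson--Webb model that returns an exactly envy-free division of the entire cake, for arbitrary nonatomic valuations, using $O(n^3\log^2 n)$ queries in expectation. The best previous bounds were $\widetilde O(n^5)$ for randomized protocols and $O(n^6\log n)$ for deterministic ones; the known lower bound is $\Omega(n^2)$. The same protocol divides chores.

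Moreover, the protocol can be steered to within $\eps$ of any given fractional envy-free division, such as a Nash-optimal one or the equal split. For the equal split with $\eps=n^{-2}$ we prove that $\Omega(n^3)$ queries are necessary. Hence the query complexity of near-perfect envy-free division is $n^3$, up to logarithmic factors.
\end{abstract}

\section{Introduction}

A fair division may be easy to describe and hard to find. For example, \citet{SS} show that the division of a cake that maximizes the product of utilities is envy-free, Pareto-optimal, resource-monotonic and population-monotonic. Yet a mediator who wants to implement it does not know the agents' valuations, and can learn about them only by asking questions. Their paper ends by asking how such divisions can be computed for general valuations.

This difficulty is present already for the most basic of these properties, \emph{envy-freeness}: no agent should prefer the piece of another. Its cost is the central algorithmic question in cake-cutting. A finite protocol for $n$ agents was found only in 1995, a bounded one in 2016, and polynomial ones in 2026. The best bound so far is $\widetilde O(n^5)$ expected queries, against a lower bound of $\Omega(n^2)$.

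The present paper lowers the upper bound to $O(n^3\log^2 n)$, which is within a factor $\widetilde O(n)$ of optimal. The protocol is randomized, but its output is always complete and exactly envy-free. It works equally for chores, where the best previous bound was $O(n^7\log n)$.

We begin (\textbf{Section \ref{sec:protocol}}) with the main theorem and the recursion that proves it. The recursion breaks a group of agents into subgroups that can never envy each other again, so it has fewer than $n$ steps. The problem is to make each step cost about $n^2$ queries on average.

Next (\textbf{Section \ref{sec:split}}) we treat agents whose disagreement is visible, that is, at least inverse-polynomial. Here we round a fractional division. The rounding pays only for agents who disagree with each other, and their disagreement is then used to put them in different subgroups. So an expensive step always makes a proportionate amount of progress.

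After that (\textbf{Section \ref{sec:open}}) we treat the hard case, in which the disagreement is nonzero but arbitrarily small. We measure its typical size $q$ on random intervals. With $O(n^2)$ queries we allocate all the cake except a residue of size about $q$, and we give each of two subgroups an advantage of about $q$ over the whole of the other (both up to polynomial factors). The subgroups come from comparing the dual solutions of two assignment problems. Relative to the new residue, the disagreement is visible.

Lastly (\textbf{Section \ref{sec:steer}}) we show that exact envy-freeness can be added to any fractional envy-free division at a small loss. This gives exactly envy-free divisions that are nearly Nash-optimal for Lipschitz densities, and ones that are nearly perfect for all valuations. For the latter we prove a matching cubic lower bound.

\section{Related Work}

The first finite envy-free protocol for $n$ agents is due to \citet{BT}, and the first bounded one to \citet{AM}. \citet{YB} reduced the bound to $n^{O(1)}2^n$, and \citet{Psomas} gave an elementary protocol with $2^{O(n\log n)}$ queries. \citet{MS} obtained the first polynomial bound, $\widetilde O(n^{30})$ in expectation. \citet{FH} improved it to $O(n^{12}\log n)$ for both cake and chores. \citet{Aziz} gave deterministic protocols with $O(n^6\log n)$ queries for cake and $O(n^7\log n)$ for chores. He also reports a research note of Mackenzie and Suzuki, dated 12 November 2026, with an expected bound of $\widetilde O(n^5)$ for cake.

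\citet{Procaccia} proved that $\Omega(n^2)$ queries are necessary, and \citet{FH} extended this to randomized protocols and to chores. They point out that a cubic lower bound was once announced, but that its proof is missing from the public source. We do not rely on that announcement.

Several of our tools are borrowed. Letting agents part once their advantage exceeds the value of the residue goes back to \citet{BT} and \citet{AM}. Turning a disagreement into strict advantages underlies super-envy-free division \citep{Barbanel} and is also used by \citet{AM}. Subsidies are dual solutions of the assignment problem \citep{ShSh}; we use them in the form given by \citet{HS} and \citet{Brustle}. Repairing envy while keeping old bundles whole appears in \citet{Psomas} and \citet{MS}, and the latter pay subsidies in cake with the help of random cuts. Our rounding follows \citet{AG}, with the weighted-median cuts of \citet{Aziz}.

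Two ingredients are, to our knowledge, new. The first is the construction of Section \ref{sec:open}, which separates a whole group in one step of quadratic cost. The protocols of \citet{FH} and \citet{Aziz} build such a separation from advantages for single pairs of agents. The second is the charging of the rounding cost to the number of subgroups created.

\section{Model}

\subsection{Cake-cutting}

There are $n\ge2$ agents and a cake $C=[0,1]$. Agent $i$ has an \emph{absolute} value measure $\vabs_i$, which is a finite, nonnegative and nonatomic Borel measure on $C$. A \emph{slice} is a finite union of intervals; single points are ignored throughout. A \emph{division} is a partition of $C$ into slices $X_1,\dots,X_n$, called \emph{pieces}.

To treat cake and chores together we fix a sign: $\sigma=+1$ for cake and $\sigma=-1$ for chores. A division is \emph{envy-free} if
\[
\sigma\vabs_i(X_i)\ge\sigma\vabs_i(X_k)\qquad\text{for all } i,k.
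\]
We may suppose that $\vabs_i(C)>0$ for all $i$. Indeed, an agent with $\vabs_i(C)=0$ can be given no cake, or all the chores.

\subsection{Queries}

A protocol may ask two kinds of queries \citep{RW}. An \emph{evaluation} asks an agent for $\vabs_i([x,y])$. A \emph{cut} gives her $x$ and a feasible value $\alpha$, and asks for the leftmost $y\ge x$ with $\vabs_i([x,y])=\alpha$. Only queries are counted. A \emph{Las Vegas} protocol may draw uniform random numbers; it must halt with probability one and must never return a wrong answer. Expectations are over these draws, for fixed valuations.

Let $G$ be a group of $m$ agents. A point $x$ is \emph{recorded} for $G$ if all its members have evaluated $[0,x]$; this takes $m$ queries. A slice is recorded if all its endpoints are, and then its values are known.

Let $R$ be a recorded slice. An \emph{$R$-interval} is a slice of the form $R\cap[x,y]$. We can treat $R$ as a single interval. To evaluate or cut a prefix of $R$, we locate the relevant component from the recorded values and ask one query.

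\subsection{Subsidies}

Suppose that $m$ agents are assigned $m$ items, one each, and that $a_{ik}$ is the utility of agent $i$ for item $k$. The \emph{envy} of the assignment is the largest amount by which an agent prefers some item to her own. Numbers $s_1,\dots,s_m$, called \emph{subsidies}, \emph{support} the assignment if the item of each agent $i$ maximizes $a_{ik}+s_k$. Adding a constant to all subsidies preserves this property. The following lemma is essentially known \citep{HS,Brustle}.

\begin{lemma}\label{lem:subsidy}
If some assignment has envy at most $\eps$, then some assignment is supported by subsidies in $[0,m\eps]$.
\end{lemma}
\begin{proof}
See Appendix.
\end{proof}

Unless we say otherwise, after applying the lemma we rename the items so that agent $i$ holds item $i$.

\subsection{An example}

In the following cake, Alice holds the first slice, Bob holds the second, and the third is not yet allocated.
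\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline $\vabs_A$ & $1+q$ & $1$ & $x$\\
\hline $\vabs_B$ & $1$ & $1+q$ & $x$\\
\hline
\end{tabular}
\end{center}
Each agent has an advantage of $q$. If $x\le q$, then no way of dividing the third slice creates envy, and the two agents can be dealt with separately. If $x$ exceeds $q$ by a polynomial factor, a logarithmic number of halvings closes the gap. But $q$ can be arbitrarily small, so halving alone gives no bound in terms of $n$. A protocol has to jump directly to the scale of $q$.

\section{The Protocol}\label{sec:protocol}

Our main theorem is:

\begin{theorem}\label{thm:main}
For both cake and chores, there is a Las Vegas protocol that returns an envy-free division using $O(n^3\log^2 n)$ queries in expectation. The division consists of $O(n^2\log^2 n)$ intervals.
\end{theorem}

Throughout the paper we use the constants
\[
M:=100n,\qquad \delta:=M^{-8},\qquad \eta:=M^{-25}.
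\]
The recursion works on the following objects.

\begin{definition}
A \emph{task} consists of a group $G$ of $m$ agents, a \emph{bundle} $B_i$ for each $i\in G$, and a \emph{residue} $R$. These are pairwise-disjoint slices, recorded for $G$, and $\vabs_i(R)>0$ for all $i\in G$. The \emph{relative} value measures of the task are $v_i:=\vabs_i/\vabs_i(R)$.

A \emph{solution} gives each member of $G$ one whole bundle (not necessarily her own) and a part of $R$, so that everything is allocated and there is no envy within $G$. A task \emph{reduces} to a list of tasks if any solutions of the latter together form a solution of the former.
\end{definition}

\begin{definition}
A task is \emph{ready} if $\sigma v_i(B_k)\le\sigma v_i(B_i)+\delta$ for all $i,k\in G$.
\end{definition}

Two agents $i,j$ are \emph{$\beta$-apart} if $|v_i(J)-v_j(J)|\ge\beta$ for some recorded $R$-interval $J$.

\begin{definition}\label{def:open}
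A task is \emph{open} if we know subsidies $s_k$ with $|s_k|\le 1/(16m)$, a partition $\mathcal P_0$ of $G$, and a nonempty set $A_0\subseteq G$ such that:
\begin{itemize}
\item[(a)] $\sigma v_i(B_i)+s_i\ge\sigma v_i(B_k)+s_k$ for all $i,k\in G$, and the difference is at least $\eta$ whenever $i$ and $k$ lie in different parts of $\mathcal P_0$;
\item[(b)] every two members of $A_0$ are $\eta$-apart;
\item[(c)] $|\mathcal P_0|\ge2$ or $|A_0|\ge2$.
\end{itemize}
\end{definition}

The protocol alternates between two steps.

\begin{lemma}[Splitting]\label{lem:split}
An open task with $m$ agents can be reduced, deterministically, to $c\ge2$ ready tasks whose groups partition $G$. This takes $O(cm^2\log^2 n)$ queries and adds $O(cm\log^2n)$ endpoints to the bundles and residues.
\end{lemma}

\begin{lemma}[Opening]\label{lem:open}
A ready task with $m\ge2$ agents can be either solved, or reduced to an open task with the same group. This takes $O(m^2)$ queries in expectation and adds $O(m)$ endpoints.
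\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show how to solve any ready task with at most $n$ agents. The theorem is the case in which all bundles are empty and $R=C$.

A single agent takes her bundle and the residue. For a larger group, apply Lemma \ref{lem:open}. If it does not solve the task, apply Lemma \ref{lem:split} and recurse.

A split into $c$ groups increases the total number of groups by $c-1\ge c/2$. Hence the numbers $c$ over all splits sum to less than $2n$, and the splits cost $O(n^3\log^2n)$ queries in total. Each opening is followed by a split or finishes a group of at least two agents. So there are fewer than $n$ openings, and they cost $O(n^3)$ queries in expectation. The endpoints are counted in the same way.
\end{proof}

\section{Splitting an Open Task}\label{sec:split}

In this section we prove Lemma \ref{lem:split}. If the residue could be shared fractionally, we could pay the subsidies exactly and turn every visible disagreement into an advantage. So we first show how to round a fractional plan.

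\subsection{Rounding}

A \emph{plan} is a list of nonnegative functions $f_1,\dots,f_z$ on $R$ that sum to $1$. We require that $R$ is partitioned into recorded $R$-intervals, called \emph{cells}, on each of which all the $f_k$ are constant.

\begin{lemma}\label{lem:round}
Consider a plan with $z\le 2m$ functions and $b$ cells, and let $0<\xi<1$. Put
\[
T:=\lceil\log_{4/3}(8m^3/\xi)\rceil,\qquad \beta:=\frac{\xi}{2T\max(b,4m^2)}.
\]
We can find a partition of $R$ into recorded slices $Z_1,\dots,Z_z$ with
\[
\Big|v_i(Z_k)-\int f_k\,dv_i\Big|\le\xi\qquad\text{for all } i\in G \text{ and all } k,
\]
together with a nonempty set $A'\subseteq G$ whose members are pairwise $\beta$-apart. This takes $O(|A'|m^2T)$ queries and creates $O(|A'|mT)$ new endpoints.
\end{lemma}

\begin{proof}
Let $\mu:=\sum_{i\in G}v_i$. Any cell $J$ can be \emph{bisected} into two cells of $\mu$-measure at most $\frac34\mu(J)$, with $O(m)$ queries. Each agent marks a point that halves $J$ in her eyes, and we record a weighted median of the marks, where agent $i$ has weight $v_i(J)$. For each of the two sides, agents of total weight at least $\mu(J)/2$ value that side at no more than half of $J$. This gives the bound.

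We maintain fractions $x_{J,k}\ge0$ with $\sum_k x_{J,k}=1$, initially those of the plan. A cell is \emph{shared} if at least two of its fractions are positive. Cells that are not shared are never touched again. Let $A'$ initially contain one arbitrary agent, and repeat the following round $T$ times.
\begin{enumerate}
\item While some agent differs from each member of $A'$ by at least $\beta$ on some shared cell (which may depend on the member), add her to $A'$.
\item Consider all fractional assignments of the shared cells that leave $\sum_J x_{J,k}v_j(J)$ unchanged for every $k$ and every $j\in A'$. Move to a vertex of this polytope.
\item Bisect every cell that is still shared. Both halves inherit its fractions.
\end{enumerate}
At the end, give each shared cell to an arbitrary $Z_k$.

By Step 1, the members of $A'$ are pairwise $\beta$-apart. The polytope in Step 2 has one equation per cell and $z|A'|$ further equations. A vertex has no more positive entries than there are equations, and every cell has a positive entry. So at most $z|A'|\le2m|A'|$ cells remain shared. This gives the bounds on queries and endpoints. It also shows that there are at most $4m^2$ shared cells after each round.

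It remains to bound the error. After Step 1, every agent $i$ is within $\beta$ of some $j\in A'$ on all shared cells. Step 2 preserves the sums of agent $j$, so it changes each sum of agent $i$ by at most $\beta\max(b,4m^2)$. Step 3 changes no sum. Over $T$ rounds the change is at most $\xi/2$. A cell that is shared at the end has been bisected $T$ times, and $\mu(R)=m$. So the final step changes each sum by at most $4m^2\cdot m(3/4)^T\le\xi/2$.
\end{proof}

\subsection{From disagreements to subgroups}

\begin{proof}[Proof of Lemma \ref{lem:split}]
We make a sequence of attempts, each on the original task. Attempt $j$ starts with a number $\eta_j\le\eta$ and a set $A_j$ of agents who are pairwise $\eta_j$-apart. The first attempt uses $\eta_0=\eta$ and the set $A_0$ of Definition \ref{def:open}.

\textbf{The subgroups.} A \emph{test} is a pair $(J,\theta)$, where $J$ is a recorded $R$-interval, $\theta\in[0,1]$, and
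\[
|v_i(J)-\theta|\ge\frac{\eta_j}{2m}\qquad\text{for all } i\in G.
\]
It divides the agents into two sides, according to the sign of $v_i(J)-\theta$. If two agents differ by at least $\eta_j$ on $J$, then some test separates them: at most $m-2$ other values lie between theirs, and we take $\theta$ in the middle of the longest gap.

Adding tests one at a time, we obtain fewer than $m$ tests $(J_t,\theta_t)$ that together separate all members of $A_j$. Let $\mathcal P$ be the common refinement of $\mathcal P_0$ and these tests. Its number of parts is $c\ge\max(2,|A_j|)$.

\textbf{The plan.} Put
\[
\alpha:=\frac1{16m^2},\qquad \gamma:=\frac{\alpha\eta_j}{2m},\qquad \rho:=\frac{\gamma}{4m},\qquad \xi:=\frac{\delta\rho}{4}.
\]
Let $S_t:=\{k\in G:\sigma(v_k(J_t)-\theta_t)>0\}$. For $k\in G$ define functions on $R$ by
\[
g_k:=\sigma s_k+\alpha\sum_{t:\,k\in S_t}(\mathbf 1_{J_t}-\theta_t),\qquad
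f_k:=\frac{1-c\rho}{m}+g_k-\frac1m\sum_{l\in G}g_l .
\]
We have $|g_k|\le1/(8m)$ and $c\rho\le1/2$, so $f_k\ge0$. The functions $f_k$, together with one constant function $\rho$ for each part of $\mathcal P$, form a plan with at most $2m$ functions and at most $2m$ cells.

Under this plan, the utility of agent $i$ for bundle $k$ is
\[
\sigma v_i(B_k)+\sigma\!\int f_k\,dv_i
=\sigma v_i(B_k)+s_k+\alpha\sum_{t:\,k\in S_t}\sigma\big(v_i(J_t)-\theta_t\big)+(\text{a term independent of }k).
\]
For $k=i$, the sum contains exactly the positive terms. For any other $k$, each test that separates $i$ from $k$ lowers the sum by at least $\eta_j/(2m)$. Combining this with Definition \ref{def:open}(a), the plan has no envy, and $i$ has an advantage of at least $\gamma$ over every $k$ in another part of $\mathcal P$.

\textbf{The cost.} Round the plan by Lemma \ref{lem:round}, obtaining $A'$ and $\beta$. If $|A'|\le2c$, accept the attempt. Otherwise start attempt $j+1$ with $A_{j+1}:=A'$ and $\eta_{j+1}:=\beta$.

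After a rejected attempt, the new value of $c$ is at least $|A'|$, so it more than doubles. Hence there are at most $\log_2m$ attempts. Also,
\[
\log(1/\eta_{j+1})\le\log(1/\eta_j)+O(\log n)+O(\log\log(1/\eta_j)).
\]
By induction $\log(1/\eta_j)=O(\log^2n)$, so $T=O(\log^2n)$ in every attempt. The sizes $|A'|$ over all attempts sum to $O(c)$, where $c$ refers to the accepted attempt. This gives the stated bounds.

\textbf{The new tasks.} Let $B'_k$ be $B_k$ together with the slice rounded from $f_k$. For each part $G_h$ of $\mathcal P$, let $R_h$ be the slice rounded from its constant function. Then $\rho/2\le v_i(R_h)\le2\rho$ for all $i\in G$. The envy of agent $i$ among the bundles $B'_k$ is at most $2\xi\le\delta v_i(R_h)$. So $G_h$, with its bundles $B'_k$ and the residue $R_h$, is a ready task.

Let $R^*:=\bigcup_hR_h$. If $i$ and $l$ are in different parts, then
\begin{equation}\label{eq:dom}
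\sigma v_i(B'_i)-\sigma v_i(B'_l)\ \ge\ \gamma-2\xi\ \ge\ 2m\rho\ \ge\ v_i(R^*).
\end{equation}
Take any solutions of the new tasks, and an agent $i\in G_h$. Let $X$ be the final piece that contains the bundle $B'_i$. It is held by a member of $G_h$, so $i$ weakly prefers her own piece to $X$. A final piece $X'$ held outside $G_h$ consists of a bundle $B'_l$ with $l\notin G_h$ and a part of $R^*$. The slices $X\setminus B'_i$ and $X'\setminus B'_l$ are disjoint subsets of $R^*$, so \eqref{eq:dom} gives $\sigma v_i(X)\ge\sigma v_i(X')$. Thus $i$ envies nobody in $G$.
\end{proof}

\section{Opening a Ready Task}\label{sec:open}

In this section we prove Lemma \ref{lem:open}. The idea is to pay subsidies with random intervals measured by a single agent. The other agents see errors in these payments. We choose a level $q$ such that errors of at most $q$ are usual, while errors of at least $q$ are not rare. The first property lets us pay any amount with error $O(q)$. The second supplies many intervals on which one agent dissents, and these will separate the group.

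Number the members of $G$ as $1,\dots,m$. The \emph{length} of a slice $Z\subseteq R$ is $|Z|:=v_1(Z)$. An interval $[a,b]\subseteq[0,1]$ stands for the $R$-interval between agent 1's marks for the relative values $a$ and $b$, where the marks for $0$ and $1$ are the two ends of $R$. Put
\[
\ell:=M^{-5},\qquad L:=\frac1m-45\ell,\qquad h:=L+45m\ell\ \ge\ \frac1m .
\]
Agent 1 cuts $R$ into the \emph{stock} $H=[0,h]$ and intervals $P_2,\dots,P_m$ of length $L$. We record all of them.

\textbf{The alarm.} If at any moment two agents turn out to be $\eta$-apart, we stop and return the original task. It is open: take these two agents as $A_0$, take the trivial partition, and reassign the bundles by Lemma \ref{lem:subsidy}, with subsidies at most $m\delta\le1/(16m)$. So from now on we may assume that
\begin{equation}\label{eq:noalarm}
\big|v_i(J)-|J|\big|<\eta\qquad\text{for all $i$ and all recorded $R$-intervals $J$.}
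\end{equation}

\subsection{Calibration}

A \emph{random interval} has a left endpoint uniform in $[0,h-2\ell]$ and, independently, a length uniform in $[\ell,2\ell]$. We record three independent batches, each of $K$ random intervals, where $K=\Theta(m)$. This takes $O(m^2)$ queries.

From the first batch, let $\tau_i$ be a sample value that is a median of the ratios $v_i(J)/|J|$. Define the \emph{calibrated value} and the \emph{error} of agent $i$ by
\[
u_i:=v_i/\tau_i,\qquad e_i(Z):=u_i(Z)-|Z|\quad(Z\subseteq R),\qquad \|Z\|:=\max_i|e_i(Z)|.
\]
The errors are additive, and $e_1\equiv0$.

From the second batch, let $q$ be the smallest number such that at least $93\%$ of the batch has $\|J\|\le q$. Call an interval \emph{clean} if $\|J\|\le q$.

In the third batch, take the first interval $J$ with $\|J\|\ge q$; if there is none, start over. Choose an agent $d$ (the \emph{dissenter}) and a sign $\zeta\in\{+1,-1\}$ with $\zeta e_d(J)\ge q$.

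By \eqref{eq:noalarm} we have $|\tau_i-1|\le\eta/\ell=M^{-20}$. Hence every recorded $R$-interval has $\|J\|\le4M^{-20}$. In particular:
\begin{equation}\label{eq:small}
q\le4M^{-20},\qquad\text{and}\qquad\|Z\|\le M^{-18}\ \text{ if $Z$ is a signed sum of at most $M$ recorded $R$-intervals.}
\end{equation}

\begin{lemma}\label{lem:calib}
For a suitable $K=\Theta(m)$, with probability at least $0.9$ either the alarm sounds or a fresh random interval $J$ satisfies:
\begin{itemize}
\item[(i)] $\Pr[e_i(J)\ge0]\ge0.4$ and $\Pr[e_i(J)\le0]\ge0.4$ for every $i$;
\item[(ii)] $\Pr[J\text{ is clean}]\ge0.9$;
\item[(iii)] $\Pr[\zeta e_d(J)\ge q]\ge1/(1000m)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use the Dvoretzky--Kiefer--Wolfowitz inequality \citep{Massart}: the empirical distribution function of $K$ independent samples is everywhere within $\eps$ of the true one, except with probability at most $2e^{-2K\eps^2}$. Apply it with $\eps=0.02$ to the $m$ ratios in the first batch and to $\|J\|$ in the second. For a large enough constant in $K$, all these estimates hold with probability at least $0.99$. They imply (i) and (ii), and also $\Pr[\|J\|\ge q]\ge0.05$.

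The third batch then contains an interval with $\|J\|\ge q$ with probability at least $0.99$. There are $2m$ pairs $(d,\zeta)$. The events $\{\zeta e_d(J)\ge q\}$ of the pairs that violate (iii) have total probability at most $0.002$. So the chosen pair violates (iii) with probability at most $0.002/0.05=0.04$.
\end{proof}

Properties (i)--(iii) are used only for counting queries. We assume them until Subsection \ref{sub:finish}.

\subsection{Drawing from the stock}

Every slice that we draw from the stock is recorded and \emph{reserved}, so that later slices avoid it. In total at most $70m\le M$ intervals will be reserved, each of length at most $2\ell$.

\begin{lemma}\label{lem:draw}
Each of the following can be drawn from the unreserved part of $H$ with $O(m)$ expected queries:
\begin{itemize}
\item[(a)] an interval with length in $[\ell,2\ell]$ and $\zeta e_d\ge q$;
\item[(b)] an interval with length in $[\ell,2\ell]$ and $\zeta e_d\le0$;
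\item[(c)] for any given $y\in[7.5\ell,10.5\ell]$, a \emph{filler}: a union $F$ of six intervals with $|F|=y$ and $\|F\|\le6q$;
\item[(d)] for any given $\lambda\in[0,\ell/2]$, an interval $R'$ with $|R'|=\lambda$ and $\|R'\|\le2q$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case we repeat a random trial until it succeeds. An interval of length at most $2\ell$ with a uniform left endpoint meets a reserved interval with probability at most $M\cdot4\ell\cdot2m\le M^{-3}$.

For (a) and (b), try random intervals. Only agents $1$ and $d$ are asked, so a trial costs $O(1)$ queries. By (i) and (iii) it succeeds with probability $\Omega(1/m)$. Only the successful interval is recorded.

For (c), we draw three pairs of clean intervals, each pair of total length $y/3\in[2.5\ell,3.5\ell]$. The numbers $x$ such that both $x$ and $y/3-x$ lie in $[\ell,2\ell]$ form an interval of length at least $\ell/2$. Choose $x$ uniformly from it, and try two intervals of lengths $x$ and $y/3-x$ with independent uniform left endpoints. The law of each of them is at most twice the law of a random interval. By (ii), both are clean with probability at least $0.6$. With probability at least $1/2$ they are also disjoint and unreserved. A trial costs $O(m)$ queries.

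For (d), choose $x$ uniformly in $[\ell,2\ell-\lambda]$. Try two intervals of lengths $x$ and $x+\lambda$ with the same uniform left endpoint. As before, with probability at least $1/2$ both are clean and unreserved. Let $R'$ be their difference.
\end{proof}

We first draw the new residue $R'$ by part (d), with
\[
\lambda:=M^4q\le4M^{-16}.
\]

\subsection{Two pools}

The next lemma is the heart of the protocol. The dissent of one agent yields advantages between all the members of two subgroups, in both directions.

\begin{lemma}\label{lem:pools}
With $O(m^2)$ expected queries we can find disjoint slices $Q_1,\dots,Q_m\subseteq H\setminus R'$, subsidies $s^Q_k$, and a partition $G=G^+\cup G^-$ with the following properties.
\begin{itemize}
\item[(a)] Each $Q_k$ consists of at most $32$ intervals, $\big||Q_k|-36\ell\big|\le M^{-17}$, and $|s^Q_k|\le25mq$.
\item[(b)] $\sigma u_i(Q_i)+s^Q_i\ge\sigma u_i(Q_k)+s^Q_k$ for all $i,k$. The difference is at least $q/(2m)$ when $i$ and $k$ are on different sides.
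\item[(c)] If $q>0$, both sides are nonempty.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Building a pool.} We build two pools of $m$ slices each. The first uses intervals of type (a) in Lemma \ref{lem:draw}, and the second uses intervals of type (b). Otherwise the construction is the same.

Form slices $X_1,\dots,X_m$, adding intervals to each one until its length reaches $26\ell$. Each $X_k$ has between $13$ and $26$ intervals, and $26\ell\le|X_k|<28\ell$.

Apply Lemma \ref{lem:subsidy} to the utilities $\sigma e_i(X_k)$. By \eqref{eq:small}, any assignment has envy at most $2M^{-18}$. After a shift, we get supporting subsidies $p_k\in[-M^{-17},0]$ with $\max_kp_k=0$. Add to $X_k$ a filler $F_k$, chosen so that $W_k:=X_k\cup F_k$ has length $36\ell+\sigma p_k$. The required length of $F_k$ lies in $[7.5\ell,10.5\ell]$. Now
\[
\sigma u_i(W_k)=36\sigma\ell+\big(\sigma e_i(X_k)+p_k\big)+\sigma e_i(F_k).
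\]
So, for the utilities $\sigma u_i(W_k)$, the assignment has envy at most $12q$. Apply Lemma \ref{lem:subsidy} again to get supporting subsidies $t_k\in[0,12mq]$, and put
\[
U_i:=\sigma u_i(W_i)+t_i=\max_k\big(\sigma u_i(W_k)+t_k\big).
\]
Agent 1 has no errors, so $U_1=36\sigma\ell+\max_k(p_k+t_k)$. Therefore
\begin{equation}\label{eq:ruler}
0\le U_1-36\sigma\ell\le12mq .
\end{equation}

\textbf{Comparing the pools.} Every slice of the first pool has $\zeta e_d\ge13q-6q=7q$. Every slice of the second has $\zeta e_d\le6q$. So we can mark the two pools with superscripts $+$ and $-$ in such a way that
\[
\sigma e_d(W^+_k)\ge\sigma e_d(W^-_l)+q\qquad\text{for all }k,l.
\]
Recall that $e_d=u_d-u_1$ on $R$. Agent $d$ could take agent 1's slice in the pool $+$, and agent 1 could take agent $d$'s slice in the pool $-$. Hence
\[
U^+_d-U^+_1\ge\sigma e_d(W^+_1),\qquad U^-_d-U^-_1\le\sigma e_d(W^-_d).
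\]
Let $\varphi_i:=U^+_i-U^-_i$. We conclude that $\varphi_d\ge\varphi_1+q$. By \eqref{eq:ruler}, also $|\varphi_1|\le12mq$.

At most $m-2$ of the numbers $\varphi_i$ lie strictly between $\varphi_1$ and $\varphi_1+q$. So there is $\theta\in[\varphi_1,\varphi_1+q]$ with
\[
|\varphi_i-\theta|\ge\frac q{2m}\qquad\text{for all }i.
\]
Let $G^+:=\{i:\varphi_i>\theta\}$ and $G^-:=G\setminus G^+$, and define
\[
(Q_i,s^Q_i):=
\begin{cases}
(W^+_i,\ t^+_i-\theta)&\text{if } i\in G^+,\\
(W^-_i,\ t^-_i)&\text{if } i\in G^-.
\end{cases}
\]
Part (a) holds because $|\theta|\le13mq$.

For (b), include the subsidies in the utilities. Agent $i$ values each slice held in $G^+$ at no more than $U^+_i-\theta$, and each slice held in $G^-$ at no more than $U^-_i$. These two bounds differ by $|\varphi_i-\theta|$. By the definition of the sides, her own slice attains the larger bound.

For (c), if $q>0$ then $d\in G^+$ and $1\in G^-$. Finally, we made $O(m)$ draws, each costing $O(m)$ expected queries.
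\end{proof}

\subsection{The rest of the residue}

The pool slices that were not selected stay in the stock. Let $P_1:=H\setminus(R'\cup Q_1\cup\dots\cup Q_m)$. It remains to allocate $P_1,\dots,P_m$.

\begin{lemma}\label{lem:rest}
With $O(m^2)$ expected queries we can distribute $P_1\cup\dots\cup P_m$ among the bundles, and reassign them, so that the resulting slices $D_1,\dots,D_m$ satisfy
\[
\sigma u_i(D_i)+s^D_i\ge\sigma u_i(D_k)+s^D_k\qquad\text{for all }i,k,
\]
with subsidies $s^D_k\in[0,6m^2q]$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:pools}(a) and the bound on $\lambda$, the length of $P_1$ is within $5M^{-16}$ of $L+9m\ell$. By \eqref{eq:small}, for every $i$, the numbers $u_i(P_1)-9m\ell$ and $u_i(P_2),\dots,u_i(P_m)$ are all within $M^{-15}$ of $L$. Define
\[
a_{i1}:=\sigma\big(u_i(B_1\cup P_1)-9m\ell\big),\qquad a_{ik}:=\sigma u_i(B_k\cup P_k)\quad(k\ge2).
\]
The task is ready and $\tau_i\ge1/2$. So the identity assignment has envy at most $2\delta+2M^{-15}\le3\delta$ for these utilities. Apply Lemma \ref{lem:subsidy}, this time without renaming the items. After a shift, we get an assignment $\pi$ supported by subsidies $p_k$ with $\sum_kp_k=0$ and $|p_k|\le3m\delta\le\ell$.

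For each $k\ge2$, draw a filler $F_k$ of length $9\ell+\sigma p_k$. It lies in $P_1$. Put
\[
D_k:=B_k\cup P_k\cup F_k\quad(k\ge2),\qquad D_1:=B_1\cup\Big(P_1\setminus\bigcup_{k\ge2}F_k\Big).
\]
Using $\sum_kp_k=0$, we get
\begin{align*}
\sigma u_i(D_k)&=a_{ik}+p_k+9\sigma\ell+\sigma e_i(F_k)\qquad(k\ge2),\\
\sigma u_i(D_1)&=a_{i1}+p_1+9\sigma\ell-\sigma\sum_{k\ge2}e_i(F_k).
\end{align*}
The last terms are at most $6q$ and $6(m-1)q$ in absolute value. So $\pi$ has envy at most $6mq$ for the utilities $\sigma u_i(D_k)$. One more application of Lemma \ref{lem:subsidy} completes the proof.
\end{proof}

\subsection{The new task}\label{sub:finish}

\begin{proof}[Proof of Lemma \ref{lem:open}]
Suppose the construction ends without an alarm. Put $B'_i:=D_i\cup Q_i$ and $s_i:=s^D_i+s^Q_i$. Each new bundle consists of one old bundle and a part of $R$, and only $R'$ is unallocated. We have $|s_i|\le6m^2q+25mq\le20m^2q$. By Lemmas \ref{lem:pools} and \ref{lem:rest},
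\begin{equation}\label{eq:sum}
\sigma u_i(B'_i)+s_i\ge\sigma u_i(B'_k)+s_k\qquad\text{for all }i,k,
\end{equation}
and the difference is at least $q/(2m)$ when $i$ and $k$ are on different sides.

\emph{Case \#1: $q=0$.} Then $R'$ is empty and all the subsidies are zero. So \eqref{eq:sum} says that we have a solution.

\emph{Case \#2: $q>0$.} We take $R'$ as the new residue. Since $|u_i(R')-\lambda|\le2q$, we have $\lambda/2\le u_i(R')\le2\lambda$. The new relative measures are $v'_i=u_i/u_i(R')$. Put
\[
a_{ik}:=\sigma v'_i(B'_k)+s_k/\lambda .
\]
Divide \eqref{eq:sum} by $u_i(R')$, and note that
\[
\Big|\frac{s_k}{u_i(R')}-\frac{s_k}{\lambda}\Big|\le20m^2q\cdot\frac{4q}{\lambda^2}=80m^2M^{-8}\le\tfrac12M^{-6},
\qquad
\frac{q}{2m\,u_i(R')}\ge\frac{M^{-4}}{4m}\ge25M^{-5}.
\]
Hence $a_{ii}\ge a_{ik}-M^{-6}$ for all $i,k$, and $a_{ii}\ge a_{ik}+24M^{-5}$ when $i$ and $k$ are on different sides.

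Apply Lemma \ref{lem:subsidy} to $G^+$ and to $G^-$ separately, without renaming. We get a reassignment $\pi$ within each side, supported there by subsidies $t_k\in[0,M^{-5}]$. For $i$ and $k$ on different sides,
\[
a_{i\pi(i)}+t_{\pi(i)}\ \ge\ a_{ii}+t_i\ \ge\ a_{ik}+t_k+23M^{-5}.
\]
The total subsidies $s_k/\lambda+t_k$ are at most $20m^2M^{-4}+M^{-5}\le1/(16m)$ in absolute value. So, after reassigning by $\pi$, the new task is open, with $\mathcal P_0=\{G^+,G^-\}$ and $A_0=\{1\}$. Every solution of it solves the original task.

\emph{The cost.} If (i)--(iii) hold, the construction uses $O(m^2)$ queries in expectation. To guard against a bad calibration, we abandon an attempt once it has used $\kappa m^2$ queries, for a large absolute constant $\kappa$, and restart from the original task. By Lemma \ref{lem:calib} and Markov's inequality, each attempt ends in an alarm or in one of the two cases with probability at least $1/2$. The correctness of these outcomes did not depend on (i)--(iii). The output uses only $O(m)$ new endpoints.
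\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
The entire protocol needs fewer than $n$ successful attempts of this kind. Each attempt costs $O(n^2)$ queries and succeeds with probability at least $1/2$, whatever happened before. So the bound $O(n^3\log^2n)$ also holds with probability at least $1-2^{-n}$.
\end{remark}

\section{Near-perfect and Nash-optimal Divisions}\label{sec:steer}

In this section $v_i:=\vabs_i/\vabs_i(C)$. Suppose the cake is partitioned into $b$ intervals. A \emph{fractional division} $x$ gives agent $k$ a fraction $x_{J,k}$ of each interval $J$. Agent $i$ values this share as $v_i(x_k):=\sum_Jx_{J,k}v_i(J)$. Envy-freeness of $x$ is defined with these values.

\begin{theorem}\label{thm:steer}
Given an envy-free fractional division $x$ and $0<\eps<1$, a Las Vegas protocol finds an envy-free division $X$ and a permutation $\pi$ such that
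\[
|v_i(X_k)-v_i(x_{\pi(k)})|\le\eps\qquad\text{for all }i,k.
\]
In particular, $\sigma v_i(X_i)\ge\sigma v_i(x_i)-\eps$ for all $i$. The expected number of queries is $O(nb+n^3\log^2n+n^3\log(1/\eps))$.
\end{theorem}
\begin{proof}
Record the $b$ intervals, and put $\rho:=\eps/2$ and $\xi:=\delta\rho/4$. Apply Lemma \ref{lem:round} to the plan that consists of the $n$ shares of $x$, each multiplied by $1-\rho$, and the constant function $\rho$. Take the first $n$ slices as bundles and the last as the residue. The envy is at most $2\xi$, and the residue is worth at least $\rho/2$ to everyone. So the task is ready, and we solve it as in Theorem \ref{thm:main}.

A final piece that contains bundle $l$ is worth between $v_i(x_l)-\rho-\xi$ and $v_i(x_l)+\rho+2\xi$ to agent $i$. This gives the first claim. The second holds because agent $i$ does not envy the holder of bundle $i$.
\end{proof}

\subsection{Near-perfect divisions}

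A division is \emph{$\eps$-perfect} if $|v_i(X_k)-1/n|\le\eps$ for all $i,k$. Taking $x$ to be the equal split in Theorem \ref{thm:steer} gives a division that is both $\eps$-perfect and exactly envy-free. For this problem the exponent $3$ cannot be improved.

\begin{theorem}\label{thm:lower}
Let $n\ge4$ and $\eps\le n^{-2}$. There are valuations on which every Las Vegas protocol for $\eps$-perfect division makes $\Omega(n^3)$ queries in every halting run.
\end{theorem}
\begin{proof}
Partition $C$ into intervals $I_1,\dots,I_n$ of ordinary length $1/n$. Let agent $i$ have density $(n+1)/2$ on $I_i$ and $1/2$ elsewhere. In an $\eps$-perfect division $X$, each set $X_k\cap I_j$ has length at most $\frac2n(\frac1n+\eps)\le3/n^2<1/n$. So an interval contained in a single piece meets at most two of the $I_j$, and has length at most $6/n^2$.

Fix a run with output $X$, and an agent $i$. The points that occur in her queries and answers cut $C$ into gaps. Suppose that some gap is longer than $6/n^2$. Then it overlaps two different pieces $X_k$ and $X_l$, and it is worth more than $2\eps$ to her. Move almost all of her value in this gap into $X_k$, or alternatively into $X_l$, keeping her density positive. Both new valuations give the same answers, so the run is the same. But their values for $X_k$ differ by more than $2\eps$, so for one of them the output is wrong.

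Hence there are at least $n^2/6$ gaps. A query involves two points, so each of the $n$ agents answers at least $(n^2/6-1)/2$ queries.
\end{proof}

\begin{corollary}
Let $\eps=n^{-a}$ for a constant $a\ge2$. The Las Vegas query complexity of finding a division that is envy-free and $\eps$-perfect is between $\Omega(n^3)$ and $O(n^3\log^2n)$.
\end{corollary}

\subsection{The Nash-optimal rule}

Here we consider cake only. The \emph{Nash welfare} of a division is the geometric mean of the values $v_i(X_i)$. A division that maximizes it exists and is envy-free, and hence gives each agent at least $1/n$ \citep[Section 5]{SS}. The same holds for fractional divisions, since these correspond to divisions of a piecewise-homogeneous cake.

For Lipschitz densities, \citet{Cohler} approximate the best utilitarian envy-free division while allowing a small envy. For the Nash-optimal rule we can avoid envy altogether.

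\begin{corollary}
Suppose that each $v_i$ has a $\Lambda$-Lipschitz density, for a known $\Lambda>0$, and let $0<\eps<1$. An exactly envy-free division with at least $1-\eps$ times the optimal Nash welfare can be found with $O(n^2\Lambda/\eps+n^3\log^2n+n^3\log(1/\eps))$ expected queries.
\end{corollary}
\begin{proof}
Partition $C$ into $b=\lceil2n\Lambda/\eps\rceil$ intervals of equal length and record them. Let $X^*$ be Nash-optimal. Give each agent the same fraction of each interval, by length, as she has in $X^*$. This changes her value by at most $\Lambda/b\le\eps/(2n)\le\frac\eps2v_i(X^*_i)$. So the Nash-optimal fractional division $x$ attains at least $1-\eps/2$ times the optimum. Apply Theorem \ref{thm:steer} to $x$ with accuracy $\eps/(2n)$. Since $v_i(x_i)\ge1/n$, each agent keeps at least $(1-\eps/2)v_i(x_i)$.
\end{proof}

\section{Conclusion and Future Work}

We showed that a cake, or a chore, can be divided completely and without envy using a near-cubic expected number of queries. This is optimal up to logarithmic factors if the division must also be near-perfect. Table \ref{tab:summary} compares the polynomial bounds for exact envy-free division.

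\begin{table}[h!]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Source} & \textbf{Protocol} & \textbf{Cake} & \textbf{Chores}\\ \hline
\citet{MS} & randomized & $\widetilde O(n^{30})$ & ---\\ \hline
\citet{FH} & randomized & $O(n^{12}\log n)$ & $O(n^{12}\log n)$\\ \hline
\citet{Aziz} & deterministic & $O(n^{6}\log n)$ & $O(n^{7}\log n)$\\ \hline
Mackenzie and Suzuki, as reported by \citet{Aziz} & randomized & $\widetilde O(n^{5})$ & ---\\ \hline
Theorem \ref{thm:main} & randomized & $O(n^3\log^2n)$ & $O(n^3\log^2n)$\\ \hline
Lower bound \citep{FH} & randomized & $\Omega(n^2)$ & $\Omega(n^2)$\\ \hline
\end{tabular}
\caption{Number of queries for a complete and exactly envy-free division.}\label{tab:summary}
\end{table}

Several questions remain.
\begin{itemize}
\item We have not determined the exponent for envy-freeness alone; it lies between $2$ and $3$. By Theorem \ref{thm:lower}, a protocol that is faster by a polynomial factor cannot always produce near-perfect pieces. It would probably also need to split the groups in a balanced way, whereas Lemma \ref{lem:pools} may separate a single agent.
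\item Randomness is used only in Lemma \ref{lem:open}. A deterministic version of that lemma with $\widetilde O(m^2)$ queries would give a deterministic near-cubic protocol.
\item We make no claim that our protocol is resource-monotonic or population-monotonic. Can a finite protocol combine exact envy-freeness with either of these properties?
\end{itemize}

\appendix
\section*{Appendix. Proof of the Subsidy Lemma}

\begin{proof}[Proof of Lemma \ref{lem:subsidy}]
Name the items so that $a_{ik}\le a_{ii}+\eps$ for all $i,k$. Let $\pi$ be an assignment that maximizes $\sum_ia_{i\pi(i)}$. In the complete directed graph on the agents, give the arc $(i,j)$ the weight $w_{ij}:=a_{i\pi(j)}-a_{i\pi(i)}$. By the choice of $\pi$, no cycle has positive weight.

Let $s_{\pi(i)}\ge0$ be the largest weight of a simple path that starts at $i$, where the empty path is allowed. Since no cycle is positive, $s_{\pi(i)}\ge w_{ij}+s_{\pi(j)}$ for all $i,j$. This says that the subsidies support $\pi$.

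Put $r_i:=a_{ii}+\eps-a_{i\pi(i)}$. Then $r_i\ge0$ and $w_{ij}\le r_i$. Also $\sum_ir_i\le m\eps$, again by the choice of $\pi$. So every simple path has weight at most $m\eps$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Alon and Graur(2021)]{AG}
Alon, N., Graur, A., 2021. Efficient splitting of necklaces. In: Proceedings of ICALP 2021.

\bibitem[Aziz(2026)]{Aziz}
Aziz, H., 2026. A deterministic polynomial-query protocol for envy-free cake cutting. arXiv:2611.30002.

\bibitem[Aziz and Mackenzie(2016)]{AM}
Aziz, H., Mackenzie, S., 2016. A discrete and bounded envy-free cake cutting protocol for any number of agents. In: Proceedings of FOCS 2016.

\bibitem[Barbanel(1996)]{Barbanel}
Barbanel, J.B., 1996. Super envy-free cake division and independence of measures. Journal of Mathematical Analysis and Applications 197, 54--60.

\bibitem[Brams and Taylor(1995)]{BT}
Brams, S.J., Taylor, A.D., 1995. An envy-free cake division protocol. The American Mathematical Monthly 102, 9--18.

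\bibitem[Brustle et~al.(2020)]{Brustle}
Brustle, J., Dippel, J., Narayan, V.V., Suzuki, M., Vetta, A., 2020. One dollar each eliminates envy. In: Proceedings of EC 2020, pp. 23--39.

\bibitem[Cohler et~al.(2011)]{Cohler}
Cohler, Y.J., Lai, J.K., Parkes, D.C., Procaccia, A.D., 2011. Optimal envy-free cake cutting. In: Proceedings of AAAI 2011.

\bibitem[Farhadi and Hajiaghayi(2026)]{FH}
Farhadi, A., Hajiaghayi, M., 2026. The query complexity of envy-free division: cake, chores, and mixed resources. arXiv:2611.11424.

\bibitem[Halpern and Shah(2019)]{HS}
Halpern, D., Shah, N., 2019. Fair division with subsidy. In: Proceedings of SAGT 2019.

\bibitem[Mackenzie and Suzuki(2026)]{MS}
Mackenzie, S., Suzuki, M., 2026. Exact envy-free cake cutting with polynomial expected queries. arXiv:2610.28535.

\bibitem[Massart(1990)]{Massart}
Massart, P., 1990. The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality. The Annals of Probability 18, 1269--1283.

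\bibitem[Procaccia(2009)]{Procaccia}
Procaccia, A.D., 2009. Thou shalt covet thy neighbor's cake. In: Proceedings of IJCAI 2009.

\bibitem[Psomas(2026)]{Psomas}
Psomas, A., 2026. Cutting a cake for human consumption: an elementary $n$-agent cake cutting protocol. arXiv:2610.30370.

\bibitem[Robertson and Webb(1998)]{RW}
Robertson, J., Webb, W., 1998. Cake-Cutting Algorithms: Be Fair if You Can. A K Peters.

\bibitem[Segal-Halevi and Sziklai(2015)]{SS}
Segal-Halevi, E., Sziklai, B., 2015. Monotonicity and competitive equilibrium in cake-cutting. arXiv:1510.05229.

\bibitem[Shapley and Shubik(1971)]{ShSh}
Shapley, L.S., Shubik, M., 1971. The assignment game I: the core. International Journal of Game Theory 1, 111--130.

\bibitem[Ye and Bai(2026)]{YB}
Ye, Q., Bai, Y., 2026. Cutting down the tower: single-exponential envy-free cake cutting. arXiv:2609.05191.

\end{thebibliography}
\end{document}
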